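\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\begin{document}

\title[On Forbidden Distances in $\mathcal{P}(\Omega)$ and in $\R^n$]
{On Forbidden Distances in $\mathcal{P}(\Omega)$ and in $\R^n$: \\
Sharp Exponents and Chromatic Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Omega$ have $n$ points, let $h$ be the binary entropy function and let $d$ be an even integer with $n/2 \le d \le n$. We show that the largest family in $\mathcal{P}(\Omega)$ with no two members at Hamming distance $d$ has $e^{n h(d/2n) + o(n)}$ members. This is the exponent of the Frankl--Wilson theorem, without the assumption that $d/2$ is a prime power. We also find the sharp exponent for two families. The same method shows that the chromatic number of $\R^n$ is at least $(\sqrt{3} - o(1))^n$. It gives the value $(2R + o(1))^n$ for the chromatic number of the $n$-dimensional sphere of radius $R$ when $1/2 < R \le \sqrt{3}/2$, and it proves the double cap conjecture up to a subexponential factor.
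\end{abstract}

\maketitle

\section*{Introduction}

Fix a set $\Omega$ with $n$ points. Write $X$ for its power set $\mathcal{P}(\Omega)$ and $X_r$ for the layer of $r$-element subsets. The orbits of the symmetric group on $X_{r_1} \times X_{r_2}$ are indexed by the Hamming distance $|x \triangle y|$, and the operators whose kernels are constant on these orbits form the algebra described by Marco and Parcet \cite{MP}. A principal use of that algebra is to bound the size of families which avoid some of the orbits. Here we forbid a single distance. Let $f(n,d)$ be the largest size of a family in $X$ with no two members at distance $d$. For odd $d$ the sets of even size form such a family. For even $d$ so does a ball of radius $d/2 - 1$, and we prove that the ball has the correct exponent:
$$f(n,d) = e^{n h(d/2n) + o(n)} \qquad (n/2 \le d \le n, \ d \mbox{ even}).$$
Logarithms are natural, and $h(p) = -p \log p - (1-p) \log (1-p)$. The formula follows from Theorem \ref{cube}, which gives the sharp exponent for a pair of families $A \subset X_{r_1}$, $B \subset X_{r_2}$ and for any distance.

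Our method applies equally to vectors with integer entries, and this is where its main consequences lie. Let $\chi(Y)$ be the least number of colours for a subset $Y$ of Euclidean space when points at distance $1$ must receive different colours. Let $\mathbb{S}^n_R \subset \R^{n+1}$ be the sphere of radius $R$. From Theorem \ref{lattice} we obtain
$$\chi(\R^n) \ge \chi(\Q^n) \ge (\sqrt{3} - o(1))^n, \qquad
\chi(\mathbb{S}^n_R) = (2R + o(1))^n \quad \Big( \frac12 < R \le \frac{\sqrt{3}}{2} \Big).$$
We also show that the largest normalized measure of a subset of $\mathbb{S}^n_1$ without orthogonal pairs is $(\sqrt{2} + o(1))^{-n}$. This is the exponent predicted by Kalai's double cap conjecture \cite{Ka} for Witsenhausen's problem \cite{Wi}. Finally, we find sets in $\R^d$ which cannot be split into fewer than $(1.632\ldots - o(1))^{\sqrt{d}}$ parts of smaller diameter.

The sharp bounds previously known to us for $f(n,d)$ in this range are algebraic. On $X_r \times X_r$, a polynomial kernel of degree less than $q$ in $|x \setminus y|$ is a combination of the first $q$ spherical functions of \cite{MP}, so it has small rank. Frankl and Wilson \cite{FW} reduce such a kernel modulo a prime, which requires $q = d/2$ to be a prime power. In this way $f(n,n/2)$, the independence number of the orthogonality graph, was determined when $n/4$ is a prime power \cite{Fr,IT}. For arbitrary even $d$, Frankl and R\"odl \cite{FR} proved bounds of the form $(2-c)^n$ with a constant which is not sharp; see also \cite{KL}. The lower bounds in geometry have rested on the same algebraic method. The best ones known to us are $(1.239\ldots + o(1))^n$ for $\chi(\R^n)$ \cite{Ra2}, $(1.268\ldots + o(1))^n$ for measurable colourings \cite{BPT}, and $(1.2255\ldots + o(1))^{\sqrt{d}}$ in Borsuk's problem \cite{KK,Ra1}. Larman and Rogers \cite{LR} proved $\chi(\R^n) \le (3+o(1))^n$. For spheres, see \cite{Ra3,Pr}.

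The argument closest to ours is that of Frankl and R\"odl. They delete one coordinate at a time, passing to sections, unions and intersections of the two families. We do something similar with long blocks of coordinates, reading one family from left to right and the other from right to left. Opposite orders also occur in the anticoncentration theorem of Rao and Yehudayoff \cite{RY} and, as a time reversal, in \cite{CFM}. What is new here is Proposition \ref{blocks}. It finds a whole sumset among the inner products of one vector with a family, while losing an arbitrarily small amount of entropy per coordinate. Sharp inequalities for the \emph{largest} inner product within a block then become sharp statements about \emph{every} inner product in an interval. Our estimates hold only up to factors $e^{o(n)}$. They do not give the exact value of $f(n,n/2)$, nor the exponent of $\chi(\R^n)$.

Section \ref{s1} contains the block argument and two arithmetic lemmas. Section \ref{s2} treats families in $\mathcal{P}(\Omega)$. In Section \ref{s3} the Santal\'o inequality is used to handle integer vectors, and Section \ref{s4} draws the geometric consequences.

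\section{Inner products by blocks} \label{s1}

For a positive integer $M$ put $I_M = \{-M, \ldots, M\}$. In this section $n = LN$, and a vector $x \in I_M^n$ is written as a sequence of blocks $x_1, \ldots, x_N \in I_M^L$. We abbreviate $x_{<j} = (x_1, \ldots, x_{j-1})$ and $x_{>j} = (x_{j+1}, \ldots, x_N)$. For a non-empty finite set $V$ of vectors, $m(V)$ is its mean and $\ip{u}{V} = \{ \ip{u}{v} : v \in V \}$. A probability measure $\nu$ has mean $m(\nu)$ and entropy $H(\nu)$. For a non-empty set $S$ of integers, $g(S)$ is the greatest common divisor of the differences of its elements, so that $g(S) = 0$ when $S$ is a single point.

\begin{Pro} \label{blocks}
Given $M$ and $\eta > 0$, the following holds for all large $L$ and all $N$. Let $A, B \subset I_M^n$ be non-empty and let $P \subset A \times B$ satisfy $|P| \ge e^{-\eta n} |A| |B|$. Then there exist a pair $(x,y) \in P$, integers $\mu_j$, non-empty sets $S_j \subset I_{M^2 L}$, and non-empty sets $U_j$ and $V_j$ of $j$-th blocks of members of $A$ and $B$ respectively $(1 \le j \le N)$, such that
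\begin{itemize}
\item[$(a)$] $\prod_j |U_j| \ge e^{-2\eta n} |A|$ and $\prod_j |V_j| \ge e^{-2\eta n} |B|$.
\item[$(b)$] For every $u \in U_j$, the set $\ip{u}{V_j}$ has the same minimum, the same maximum and the same value of $g$ as $S_j$, and $\mu_j \le \ip{u}{m(V_j)} < \mu_j + 1$.
\item[$(c)$] $\ip{x}{y} \in S_1 + \cdots + S_N \subset \ip{x}{B}$.
\item[$(d)$] Some probability measure $\nu$ on $B$ satisfies $H(\nu) \ge \log |B| - 2 \eta n$ and $|\ip{x}{m(\nu)} - \sum_j \mu_j| \le N$.
\end{itemize}
\end{Pro}

\begin{proof}
Put $D = M^2 L$. For $u \in I_M^L$ and $v \in V \subset I_M^L$ we fix a set $S(u,v,V) \subset \ip{u}{V}$ as follows. Start with $\ip{u}{v}$ and the two extreme elements of $\ip{u}{V}$. As long as the value of $g$ on the current set differs from $g(\ip{u}{V})$, add an element which replaces it by a proper divisor. The resulting set has at most $3 + \log_2 (2D)$ elements. Define the \emph{label}
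$$\tau(u,v,V) = \big( S(u,v,V), \ \lfloor \ip{u}{m(V)} \rfloor, \ \lfloor \log_2 |V| \rfloor \big).$$
The number $T$ of possible labels is $\exp O(\log^2 L)$, with a constant depending on $M$. We take $L$ so large that $2T \le e^{\eta L}$.

For all $(x,y) \in A \times B$ we define, by induction on $j$,
\begin{align*}
V_j(x,y) &= \big\{ y'_j : \ y' \in B, \ \ y'_{>j} = y_{>j}, \ \ \ell_i(x,y') = \ell_i(x,y) \mbox{ for all } i < j \big\}, \\
\ell_j(x,y) &= \tau \big( x_j, y_j, V_j(x,y) \big).
\end{align*}
This makes sense because $y_j \in V_j(x,y)$. By the same induction, $V_j(x,y)$ depends on $x$ only through $x_{<j}$, and $\ell_j(x,y)$ only through $x_1, \ldots, x_j$. Choose the sequence of labels $\ell_j = (S_j, \mu_j, \kappa_j)$ which occurs most often on $P$, and let $P'$ be the set of pairs in $P$ having this sequence. Then $|P'| \ge T^{-N} |P|$.

For a set $V$, let $U_j(V)$ consist of the $j$-th blocks $u$ of members of $A$ such that $\tau(u,v,V) = \ell_j$ for some $v \in V$. Among the sets $V_j(x,y)$ with $(x,y) \in P'$, let $V_j$ be one for which $U_j(V_j)$ is largest, and put $U_j = U_j(V_j)$. Property $(b)$ follows from the definition of the label, and $|V_j| \ge 2^{\kappa_j}$.

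We count $P'$ in two ways. First fix $y$ and list the blocks of $x$ from left to right. Once $x_{<j}$ is known, the set $V_j(x,y)$ is determined and $x_j$ lies in $U_j(V_j(x,y))$. Hence $|P'| \le |B| \prod_j |U_j|$. Next fix $x$ and list the blocks of $y$ from right to left. Since the labels are prescribed, $y_{>j}$ determines $V_j(x,y)$, a set which contains $y_j$ and has fewer than $2^{\kappa_j + 1}$ elements. Hence $|P'| \le |A| \prod_j 2^{\kappa_j + 1}$. These inequalities give $(a)$, as well as
\begin{equation} \label{kappa}
\prod_j 2^{\kappa_j} \ge e^{-2\eta n} |B|.
\end{equation}

Now fix any $(x,y) \in P'$. Since $\ip{x_j}{y_j} \in S_j$, the first assertion in $(c)$ holds. For $0 \le j \le N$ let
$$G_j = \big\{ y'_{>j} : \ y' \in B, \ \ \ell_i(x,y') = \ell_i \mbox{ for all } i \le j \big\}.$$
Thus $G_0 = B$, and $G_N$ consists of the empty sequence. Suppose that $j \ge 1$ and that $w \in G_j$ comes from $y'$. Then the set $V = \{ v : (v,w) \in G_{j-1} \}$ equals $V_j(x,y')$, so $\tau(x_j, y'_j, V) = \ell_j$. In particular
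\begin{equation} \label{fibre}
S_j \subset \ip{x_j}{V}, \qquad \lfloor \ip{x_j}{m(V)} \rfloor = \mu_j, \qquad |V| \ge 2^{\kappa_j}.
\end{equation}
We can therefore build a member of $B$ by starting from the empty sequence and, for $j = N, \ldots, 1$, prefixing to the current $w \in G_j$ any element $v$ of this set $V$. Given $s_j \in S_j$ for each $j$, \eqref{fibre} allows us to choose $v$ with $\ip{x_j}{v} = s_j$ at every step. This proves $(c)$. If instead $v$ is chosen uniformly in $V$ at every step, we obtain a probability measure $\nu$ on $B$, and $(d)$ follows from \eqref{kappa} and \eqref{fibre}.
\end{proof}

To use $(c)$ we need to know when a sumset has no gaps.

\begin{Lem} \label{sumset}
For every $D$ there is a constant $C$ with the following property. Let $S_1, \ldots, S_N \subset I_D$ be non-empty, let $Q$ be a positive integer, and assume that $g(S_j)$ is a positive divisor of $Q$ for at least $C$ indices $j$. If $s \in S_1 + \cdots + S_N$, then this sumset contains every integer $z \equiv s \pmod Q$ with
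$$\sum_j \min S_j + C \le z \le \sum_j \max S_j - C.$$
\end{Lem}

\begin{proof}
If $S \subset I_D$ and $g = g(S) > 0$, then $g$ is the difference of two elements of the $k_0$-fold sumset of $S$, for some $k_0$ depending only on $D$. With $k = 2Dk_0$, the $k$-fold sumset of $S$ thus contains a progression $p, p+g, \ldots, p + 2Dg$. If $C \ge 2^{2D+1} k$, there is a set $J$ of $k$ indices for which the $S_j$ are all equal to one set $S$, and $g = g(S)$ divides $Q$. Write $s = \sum_j s_j$ with $s_j \in S_j$, and put $s' = \sum_{j \notin J} s_j$. All elements of the $k$-fold sumset of $S$ are congruent modulo $g$, so $s' + p \equiv z \pmod g$.

Group the indices $j \notin J$ according to the value of $\max S_j - s_j$. Divide each group into bundles of $g$ indices, leaving fewer than $g$ unused. If we replace $s_j$ by $\max S_j$ in one bundle after another, the sum increases from $s'$ in steps which are multiples of $g$ and at most $2Dg$. It ends within $4D^2 g \le 8D^3$ of $\sum_{j \notin J} \max S_j$. In the same way we can descend from $s'$ towards $\sum_{j \notin J} \min S_j$. Adding the progression to all these sums, we obtain every integer congruent to $z$ modulo $g$ in an interval whose ends are within $8D^3 + 2Dk$ of $\sum_j \min S_j$ and $\sum_j \max S_j$. It remains to take $C \ge 8D^3 + 2Dk$.
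\end{proof}

The hypothesis on $g(S_j)$ will be checked with a weighted form of Odlyzko's bound \cite{Od} for the number of vertices of the cube in a subspace. For a summable function $w : \Z \to [0,\infty)$ and $U \subset \Z^L$, let $w(U)$ be the total mass of $U$ for the product weight. Put $\theta = \sum_z w(z)$, and let $\theta_q$ be the largest sum of $w$ over a residue class modulo $q$.

\begin{Lem} \label{modular}
Let $U, V \subset \Z^L$ be non-empty. If a prime $q$ divides $\ip{u}{v - v'}$ for all $u \in U$ and $v, v' \in V$, then $w(U) \, w(V) \le (\theta \theta_q)^L$.
\end{Lem}

\begin{proof}
Let $k$ be the dimension of the span of $V - V$ modulo $q$. The reduction of $V$ lies in an affine subspace of dimension $k$, on which some $k$ coordinates determine all the others. Hence $w(V) \le \theta^k \theta_q^{L-k}$. The reduction of $U$ lies in a subspace of dimension $L - k$, so $w(U) \le \theta^{L-k} \theta_q^k$.
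\end{proof}

\section{Forbidden distances in $\mathcal{P}(\Omega)$} \label{s2}

We identify sets with their indicator vectors. Let $\varphi : [0, \log 2] \to [0,1/2]$ be the inverse of $h$. It is continuous, increasing and convex. The estimate needed within a block is a standard entropy form of the isoperimetric inequality on the cube. We recall its proof by Marton's coupling \cite{Ma}.

\begin{Lem} \label{harper}
Let $U, V \subset \{0,1\}^L$ be non-empty and put
$$\gamma = \varphi \big( L^{-1} \log |U| \big) + \varphi \big( L^{-1} \log |V| \big).$$
Then some pair in $U \times V$ has distance at least $\gamma L$, and some pair has distance at most $(1 - \gamma) L$.
\end{Lem}

\begin{proof}
Generate uniform elements of $U$ and $V$ simultaneously, one coordinate at a time. Let $p_i$ and $q_i$ be the conditional probabilities that their $i$-th coordinates equal $1$. We can couple these two coordinates so that they differ with probability $\min \{ p_i + q_i, 2 - p_i - q_i \}$. This is at least $\bar p_i + \bar q_i$, where $\bar p = \min \{p, 1-p\}$. By the chain rule and the concavity of $h$,
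$$\log |U| = \sum_i \mathrm{E} \, h(\bar p_i) \le L \, h \Big( \frac1L \sum_i \mathrm{E} \, \bar p_i \Big),$$
and likewise for $V$. So the expected distance is at least $\gamma L$. For the second assertion, replace the members of $V$ by their complements.
\end{proof}

\begin{The} \label{cube}
Given $\varepsilon > 0$, the following holds for all large $n$. Let $A \subset X_{r_1}$ and $B \subset X_{r_2}$ satisfy $|A| \ge e^{n h(\alpha)}$ and $|B| \ge e^{n h(\beta)}$, where $0 \le \alpha, \beta \le 1/2$. If $d \equiv r_1 + r_2 \pmod 2$ and
$$\alpha + \beta \ge \max \Big\{ \frac dn, \ 1 - \frac dn \Big\} + \varepsilon,$$
then $|x \triangle y| = d$ for some $x \in A$ and $y \in B$.
\end{The}

\begin{proof}
Let $\eta$ be small in terms of $\varepsilon$. Choose $L$ so that Proposition \ref{blocks} applies with $M = 1$ and $L + 1 \le e^{\eta L}$. We add fewer than $L$ unused points to $\Omega$, so that $n = LN$. We then pass to the largest subfamilies of $A$ and $B$ in which the $j$-th block has constant weight for every $j$, say $k_j$ and $k'_j$ respectively. For large $n$ we now have
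$$|A| \ge e^{n (h(\alpha) - 2\eta)}, \qquad |B| \ge e^{n (h(\beta) - 2\eta)}, \qquad \alpha + \beta \ge \max \Big\{ \frac dn, 1 - \frac dn \Big\} + \frac{\varepsilon}{2}.$$

Apply Proposition \ref{blocks} with $P = A \times B$, and put $a_j = L^{-1} \log |U_j|$ and $b_j = L^{-1} \log |V_j|$. By $(a)$, the averages of the $a_j$ and of the $b_j$ are at least $h(\alpha) - 4\eta$ and $h(\beta) - 4\eta$. Let $\gamma_j = \varphi(a_j) + \varphi(b_j)$. Since $\varphi$ is increasing, convex and uniformly continuous, the average of the $\gamma_j$ is at least $\alpha + \beta - \varepsilon/4$ when $\eta$ is small. The distance between $u \in U_j$ and $v \in V_j$ is $k_j + k'_j - 2\ip{u}{v}$. Therefore $(b)$ and Lemma \ref{harper} give
$$k_j + k'_j - 2 \min S_j \ge \gamma_j L, \qquad k_j + k'_j - 2 \max S_j \le (1 - \gamma_j) L.$$
Summing over $j$, we find that the integer $z = (r_1 + r_2 - d)/2$ satisfies
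\begin{equation} \label{range}
\sum_j \min S_j + \frac{\varepsilon n}{8} \le z \le \sum_j \max S_j - \frac{\varepsilon n}{8}.
\end{equation}

If $g(S_j) \ne 1$, then some prime divides $g(S_j)$. By $(b)$ we may apply Lemma \ref{modular} to $U_j$ and $V_j$, with $w$ the indicator of $\{0,1\}$. It gives $a_j + b_j \le \log 2$. For every other index, $a_j + b_j \le 2 \log 2$. On the other hand $h(p) \ge 2p \log 2$ on $[0,1/2]$, so the average of $a_j + b_j$ is at least
$$2 (\alpha + \beta) \log 2 - 8 \eta \ge (1 + \varepsilon) \log 2 - 8 \eta.$$
Hence $g(S_j) = 1$ for at least $\varepsilon N/2$ indices when $\eta$ is small. Since $L$ is fixed and $n$ is large, \eqref{range} and Lemma \ref{sumset} with $Q = 1$ show that $z \in S_1 + \cdots + S_N$. By $(c)$, $|x \cap y'| = z$ for some $y' \in B$, which means that $|x \triangle y'| = d$.
\end{proof}

\begin{Rem}
The condition on $\alpha + \beta$ is best possible apart from $\varepsilon$. Suppose that $\alpha n$ and $\beta n$ are integers. The layers $X_{\alpha n}$ and $X_{\beta n}$ have sizes $e^{n h(\alpha) - o(n)}$ and $e^{n h(\beta) - o(n)}$, and all distances between them are at most $(\alpha + \beta) n$. All distances between $X_{\alpha n}$ and $X_{(1 - \beta) n}$ are at least $(1 - \alpha - \beta) n$.
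\end{Rem}

\begin{Cor}
Uniformly for even $d$ with $n/2 \le d \le n$, we have
$$f(n,d) = e^{n h(d/2n) + o(n)}.$$
In particular $f(n,n/2) = (4 \cdot 3^{-3/4} + o(1))^n$ as $n$ runs over all multiples of $4$.
\end{Cor}

\begin{proof}
The lower bound comes from the layer $X_{d/2 - 1}$. Suppose that a family has at least $e^{n (h(d/2n) + \varepsilon)}$ members. For large $n$ its largest layer $A$ has size $e^{n h(\alpha)}$, where $\alpha \le 1/2$ and $h(\alpha) \ge h(d/2n) + \varepsilon/2$. Since $h' \le \log 3$ on $[1/4,1/2]$, we get $2\alpha \ge d/n + \varepsilon / \log 3$. Theorem \ref{cube} with $B = A$ gives two members at distance $d$.
\end{proof}

\section{The use of the Santal\'o inequality} \label{s3}

For integer vectors we replace Lemma \ref{harper} by the functional Santal\'o inequality, in the following form due to Lehec \cite{Le}; see also \cite{AKM}. From now on $\| \cdot \|$ is the Euclidean norm.

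\begin{The} \label{santalo}
Let $F_1, F_2$ be non-negative Borel functions on $\R^L$ such that $F_1(\xi) F_2(\zeta) \le e^{-\ip{\xi}{\zeta}}$ for all $\xi, \zeta$. If $F_1$ has its barycentre at the origin, then $\int F_1 \int F_2 \le (2\pi)^L$.
\end{The}

\begin{Lem} \label{polar}
Let $U, V \subset I_M^L$ be non-empty, and suppose that $\ip{u}{v - m(V)} \le \gamma L$ for all $u \in U$ and $v \in V$. Then $\gamma \ge 0$ and
$$(|U| |V|)^{1/L} \le 2 \pi e \, (\gamma + 2M).$$
\end{Lem}

\begin{proof}
Averaging over $v$ gives $\gamma \ge 0$. Let $E = [-1/2,1/2]^L$. The sets $U' = U + E$ and $V' = V - m(V) + E$ have volumes $|U|$ and $|V|$, and the barycentre of $V'$ is the origin. The inner product of a point of $U'$ and a point of $V'$ is at most
$$\gamma L + ML/2 + ML + L/4 \le (\gamma + 2M) L.$$
Apply Theorem \ref{santalo} with $F_1$ the indicator of $V'$ and $F_2$ equal to $e^{-L}$ times the indicator of $(\gamma + 2M)^{-1} U'$.
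\end{proof}

The sets we consider will be sparse enough to have parity constraints on their inner products. We deal with these by starting from a pair whose distance already has the right residue. Such pairs are supplied by the rank argument of Frankl and Wilson.

\begin{Lem} \label{residue}
Let $Q \ge 2$ be a power of two and let $B \subset \Z^n$ be finite. Then $Q$ divides $\|x - y\|^2$ for at least $(n+1)^{-2Q} |B|^2$ pairs $(x,y) \in B \times B$.
\end{Lem}

\begin{proof}
By Lucas' theorem, the polynomial $p(z) = \binom{z-1}{Q-1}$ is odd at an integer $z \ge 0$ exactly when $Q$ divides $z$. Suppose that $J \subset B$ contains no two distinct points whose squared distance is divisible by $Q$. Then the matrix $\big( p(\|x-y\|^2) \big)_{x,y \in J}$ is the identity modulo $2$, so it is non-singular. Its rows are polynomials in $y$ of degree less than $2Q$, whence $|J| \le (n+1)^{2Q}$. By Tur\'an's theorem there is such a set $J$ with $|J| \ge |B|^2 / |P|$, where $P$ is the set of pairs in the statement, diagonal included.
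\end{proof}

A ball of radius $\sqrt{bn}$ in $\R^n$ has volume $(2 \pi e b)^{n/2} e^{o(n)}$ and squared diameter $4bn$. This explains the normalization in the next theorem, where $2M$ should be regarded as an error term.

\begin{The} \label{lattice}
Given a positive integer $M$ and $r, b, \varepsilon > 0$, there is a power of two $Q$ such that the following holds for all large $n$. Let $A \subset I_M^n$ satisfy
$$\|y\|^2 \le r^2 n \quad (y \in A), \qquad |A| \ge \big( 2 \pi e \, (b + 2M) \big)^{n/2}.$$
Then every multiple $t$ of $Q$ with
\begin{equation} \label{window}
2 (r^2 - b) + \varepsilon \le \frac tn \le 4b - \varepsilon
\end{equation}
is the squared distance between two points of $A$.
\end{The}

\begin{proof}
We may assume that $r \le M$, since otherwise $r$ can be replaced by $M$. We may also assume that $r^2 < 3b$, since otherwise \eqref{window} is never satisfied. Let $\lambda > 0$ be small and put $\eta = \lambda^3$. The constants implied in $O(\lambda)$ will depend only on $M$, $r$ and $b$. Choose $L \ge 1/\lambda$ so that Proposition \ref{blocks} applies and $M^2 L + 1 \le e^{\eta L}$. Let $Q$ be a power of two with $Q \ge 4M^2 L$. After appending fewer than $L$ zero coordinates we have $n = LN$. For large $n$, this replaces $\varepsilon$ by $\varepsilon/2$ in \eqref{window} and costs at most a factor $e^{-\lambda n}$ in the lower bound for $|A|$.

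\medskip \noindent \emph{Choice of a centre.} Let $c$ be a point of $[-M,M]^n$ at which
$$Z(c) = \sum_{y \in A} e^{-\lambda \|y - c\|^2}$$
is largest. Partition $A$ according to the values of $\|y_1\|^2, \ldots, \|y_N\|^2$ and $\lfloor \|y - c\|^2 \rfloor$. For large $n$ there are at most $e^{2 \eta n}$ classes. Let $B$ be the class which contributes most to $Z(c)$, and let $\rho_1, \ldots, \rho_N$ and $K$ be the corresponding values. Every point of $B$ has squared norm $\rho = \sum_j \rho_j \le r^2 n$, and
\begin{equation} \label{partition}
|A| \, e^{-\lambda r^2 n} \le Z(0) \le Z(c) \le e^{2 \eta n} \, |B| \, e^{-\lambda K}.
\end{equation}
Since $|B| \le |A|$ and $K \ge 0$, we deduce that
\begin{equation} \label{shell}
K \le (r^2 + O(\lambda)) \, n, \qquad |B| \ge e^{-O(\lambda) n} |A|.
\end{equation}

Let $P$ be the set of pairs in $B \times B$ whose squared distance is divisible by $Q$. By Lemma \ref{residue}, $|P| \ge e^{-\eta n} |B|^2$ for large $n$. We apply Proposition \ref{blocks} to $P$, with both families equal to $B$. From $(a)$ and \eqref{shell} we get
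\begin{equation} \label{product}
\Big( \prod_j |U_j| |V_j| \Big)^{1/n} \ge 2 \pi e \, (b + 2M) \, e^{-O(\lambda)}.
\end{equation}

\medskip \noindent \emph{Position of the sumset.} Let $\nu$ be the measure in $(d)$ and put $m = m(\nu)$. By the choice of $c$ and Jensen's inequality,
\begin{align*}
\log Z(c) \ge \log Z(m) &\ge H(\nu) - \lambda \sum_{y' \in B} \nu(y') \|y' - m\|^2 \\
&\ge \log |B| - 2 \eta n - \lambda (K + 1) + \lambda \|m - c\|^2.
\end{align*}
Comparing with \eqref{partition}, we obtain $\|m - c\|^2 \le 4 \lambda^2 n + 1$. The $\nu$-average of $\|x - y'\|^2$ is therefore
$$\|x - c\|^2 + \sum_{y' \in B} \nu(y') \|y' - c\|^2 - 2 \ip{x - c}{m - c} = 2K + O(\lambda) n.$$
The same average equals $2\rho - 2 \ip{x}{m}$. Writing $\mu = \sum_j \mu_j$, we conclude from $(d)$ that
\begin{equation} \label{centre}
\rho - \mu = K + O(\lambda) n.
\end{equation}

By $(b)$, all $u \in U_j$ and $v \in V_j$ satisfy
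$$\ip{u}{v - m(V_j)} \le \max S_j - \mu_j, \qquad \ip{-u}{v - m(V_j)} \le \mu_j + 1 - \min S_j.$$
We apply Lemma \ref{polar} to $(U_j, V_j)$ and to $(-U_j, V_j)$, and average over $j$. The inequality between arithmetic and geometric means and \eqref{product} give
$$\sum_j \max S_j \ge \mu + (b - O(\lambda)) \, n, \qquad \sum_j \min S_j \le \mu - (b - O(\lambda)) \, n.$$
By $(c)$, the number $\sum_j \max S_j$ is an inner product of two vectors of squared norm $\rho$, so it is at most $\rho$. Together with \eqref{centre}, this shows that $K \ge (b - O(\lambda)) n$. Using also \eqref{shell}, we arrive at
\begin{align*}
2\rho - 2 \sum_j \max S_j &\le 2K - 2bn + O(\lambda) n \le \big( 2(r^2 - b) + O(\lambda) \big) \, n, \\
2\rho - 2 \sum_j \min S_j &\ge 2K + 2bn - O(\lambda) n \ge \big( 4b - O(\lambda) \big) \, n.
\end{align*}
If $\lambda$ is small in terms of $\varepsilon$, it follows that $z = \rho - t/2$ satisfies
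\begin{equation} \label{inside}
\sum_j \min S_j + \frac{\varepsilon n}{8} \le z \le \sum_j \max S_j - \frac{\varepsilon n}{8}.
\end{equation}

\medskip \noindent \emph{Absence of gaps.} Let $N'$ be the number of indices for which $g(S_j)$ is a power of two, $1$ included. For any other index, $g(S_j)$ is divisible by an odd prime $q$, and we use Lemma \ref{modular} with $w(k) = e^{-k^2/2r^2}$. The sum of a unimodal function along a progression of step $q$ is at most its maximum plus $1/q$ times its integral. Since $r \le M$, this gives
$$\theta \theta_q \le \big( 1 + \sqrt{2\pi} \, r \big) \big( 1 + \sqrt{2\pi} \, r/3 \big) \le 2 \pi \, (r^2/3 + M).$$
All vectors in $U_j$ and $V_j$ have squared norm $\rho_j$. Hence, for these indices,
$$|U_j| |V_j| \le e^{\rho_j / r^2} \big( 2 \pi \, (r^2/3 + M) \big)^L.$$
The right-hand side is at least $1$ for every $j$. Bounding $|U_j| |V_j|$ by $(2M+1)^{2L}$ for the remaining $N'$ indices, we obtain
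$$\Big( \prod_j |U_j| |V_j| \Big)^{1/n} \le 2 \pi e \, (r^2/3 + M) \, (2M+1)^{2N'/N}.$$
We have $b + 2M > r^2/3 + M$. So for small $\lambda$, comparison with \eqref{product} shows that $N'/N$ is bounded below by a positive constant.

For these $N'$ indices, $g(S_j)$ is a power of two not exceeding $2M^2 L$, so it divides $Q/2$. Moreover $\ip{x}{y} = \rho - \|x-y\|^2/2$ belongs to $S_1 + \cdots + S_N$, and it is congruent to $z$ modulo $Q/2$ because $(x,y) \in P$. For large $n$, \eqref{inside} and Lemma \ref{sumset} give $z \in S_1 + \cdots + S_N$. By $(c)$ there is $y' \in B$ with $\ip{x}{y'} = z$, and then $\|x - y'\|^2 = t$.
\end{proof}

\section{The chromatic number of $\R^n$} \label{s4}

We call a subset of Euclidean space \emph{independent} if it contains no two points at distance $1$. All the geometric results come from one family of finite configurations.

\begin{The} \label{configuration}
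Let $1/2 < R \le \sqrt{3}/2$ and $0 < \varepsilon < 1$. For all large $n$ there is a non-empty finite set $W \subset \Q^n$, lying on a sphere of radius at most $R$, such that every independent subset of $W$ has at most $(2R - \varepsilon)^{-n} |W|$ points.
\end{The}

\begin{proof}
Let $\delta > 0$ be small. By truncating a Gaussian variable of variance slightly less than $1$, we obtain a bounded random variable $\xi$ with $\mathrm{E} \, \xi^2 < 1$ and differential entropy greater than $\frac12 \log (2 \pi e (1 - \delta))$. Let $Y$ be the integer nearest to $\sigma \xi$, and put $M = \lceil \sigma \sup |\xi| \rceil$. We fix $\sigma$ so large that $\mathrm{E} \, Y^2 < \sigma^2$ and $2M \le \delta \sigma^2 / 4R^2$. Given $Y$, the variable $\sigma \xi$ lies in an interval of length $1$. The entropy of $Y$ is therefore at least the differential entropy of $\sigma \xi$, so
$$H(Y) > \tfrac12 \log \big( 2 \pi e (1 - \delta) \sigma^2 \big).$$
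By the law of large numbers for $n$ independent copies of $Y$, at least $e^{n H(Y) - o(n)}$ points $y \in I_M^n$ satisfy $\|y\|^2 \le \sigma^2 n$. The norm takes $O(n)$ values on them. For large $n$ we thus find among them a set $\Lambda$ of points of equal norm with
$$|\Lambda| \ge \big( 2 \pi e (1 - \delta) \sigma^2 \big)^{n/2}.$$

Put $r = \sigma$ and $b = (1 + \delta) \sigma^2 / 4R^2$. Since $4R^2 \le 3$, we have
$$2 (r^2 - b) < \sigma^2 / R^2 < 4b.$$
Apply Theorem \ref{lattice} with a margin so small that $\sigma^2/R^2$ is interior to the interval in \eqref{window}. Let $k$ be the least multiple of $Q$ with $k \ge \sigma \sqrt{n} / R$. Then $t = k^2$ satisfies \eqref{window} for large $n$. The set $W = k^{-1} \Lambda$ lies on a sphere of radius at most $R$, and the proportion of $W$ in any independent subset is at most
$$\Big( \frac{b + 2M}{(1 - \delta) \sigma^2} \Big)^{n/2} \le \Big( \frac{1 + 2\delta}{4R^2 (1 - \delta)} \Big)^{n/2}.$$
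For small $\delta$ this is the required bound.
\end{proof}

\begin{Cor}
We have $\chi(\R^n) \ge \chi(\Q^n) \ge (\sqrt{3} - o(1))^n$. Every measurable independent subset of $\R^n$ has upper density at most $(\sqrt{3} - o(1))^{-n}$.
\end{Cor}

\begin{proof}
Take $R = \sqrt{3}/2$ in Theorem \ref{configuration}. The first assertion holds because colour classes are independent. For the second, average over the translates of $W$.
\end{proof}

\begin{Cor} \label{spheres}
Let $1/2 < R \le \sqrt{3}/2$. Then $\chi(\mathbb{S}^n_R) = (2R + o(1))^n$, and the supremum of the normalized measures of the measurable independent subsets of $\mathbb{S}^n_R$ is $(2R + o(1))^{-n}$.
\end{Cor}

\begin{proof}
A sphere of radius at most $R$ in $\R^n$ is congruent to a hyperplane section of $\mathbb{S}^n_R$. So $\mathbb{S}^n_R$ contains a copy of $W$, which gives the lower bound for $\chi$. Averaging over the rotations of this copy gives the upper bound for the measure. Conversely, an open cap of diameter $1$ is independent and has measure $(2R + o(1))^{-n}$. By a theorem of Rogers \cite{Ro}, $\mathbb{S}^n_R$ can be covered by $(2R + o(1))^n$ caps of diameter less than $1$, and such a covering yields a colouring.
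\end{proof}

\begin{Rem}
For $R = 1/\sqrt{2}$, distance $1$ means orthogonality. The double cap conjecture asserts that two opposite open caps of angular radius $\pi/4$ have the largest measure among sets without orthogonal pairs. Corollary \ref{spheres} shows that they are optimal up to a factor $e^{o(n)}$.
\end{Rem}

The last consequence uses the quadratic embedding of Kahn and Kalai \cite{KK}.

\begin{Cor}
There are finite subsets of $\R^d$ which cannot be partitioned into fewer than $(2^{1/\sqrt{2}} - o(1))^{\sqrt{d}}$ parts of smaller diameter.
\end{Cor}

\begin{proof}
Let $m$ be the largest integer with $m(m+1)/2 \le d$, so that $m = (1 + o(1)) \sqrt{2d}$. Take $R = 1/\sqrt{2}$ and $n = m - 1$ in Theorem \ref{configuration}, place $W$ on $\mathbb{S}^n_R$ and rescale. We obtain a finite set of unit vectors in $\R^m$ which cannot be split into fewer than $(\sqrt{2} - o(1))^m$ parts without orthogonal pairs. Map each vector $x$ to the symmetric matrix $x \otimes x$. These matrices lie in a space of dimension at most $d$, and
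$$\| x \otimes x - y \otimes y \|^2 = 2 - 2 \ip{x}{y}^2.$$
The image thus has diameter $\sqrt{2}$, attained exactly at orthogonal pairs. The result follows from $(\sqrt{2})^{\sqrt{2d}} = (2^{1/\sqrt{2}})^{\sqrt{d}}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} S. Artstein-Avidan, B. Klartag and V. Milman, \emph{The Santal\'o point of a function, and a functional form of the Santal\'o inequality}, Mathematika \textbf{51} (2004), 33--48.

\bibitem{BPT} C. Bachoc, A. Passuello and A. Thiery, \emph{The density of sets avoiding distance 1 in Euclidean space}, Discrete Comput. Geom. \textbf{53} (2015), 783--808.

\bibitem{CFM} T. A. Courtade, M. Fathi and D. Mikulincer, \emph{Stochastic proof of the sharp symmetrized Talagrand inequality}, arXiv:2407.09465.

\bibitem{Fr} P. Frankl, \emph{Orthogonal vectors in the $n$-dimensional cube and codes with missing distances}, Combinatorica \textbf{6} (1986), 279--285.

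\bibitem{FR} P. Frankl and V. R\"odl, \emph{Forbidden intersections}, Trans. Amer. Math. Soc. \textbf{300} (1987), 259--286.

\bibitem{FW} P. Frankl and R. M. Wilson, \emph{Intersection theorems with geometric consequences}, Combinatorica \textbf{1} (1981), 357--368.

\bibitem{IT} F. Ihringer and H. Tanaka, \emph{The independence number of the orthogonality graph in dimension $2^k$}, Combinatorica \textbf{39} (2019), 1425--1428.

\bibitem{KK} J. Kahn and G. Kalai, \emph{A counterexample to Borsuk's conjecture}, Bull. Amer. Math. Soc. \textbf{29} (1993), 60--62.

\bibitem{Ka} G. Kalai, \emph{Some old and new problems in combinatorial geometry I: around Borsuk's problem}, Surveys in Combinatorics 2015, Cambridge Univ. Press, 147--174.

\bibitem{KL} P. Keevash and E. Long, \emph{Frankl--R\"odl-type theorems for codes and permutations}, Trans. Amer. Math. Soc. \textbf{369} (2017), 1147--1162.

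\bibitem{LR} D. G. Larman and C. A. Rogers, \emph{The realization of distances within sets in Euclidean space}, Mathematika \textbf{19} (1972), 1--24.

\bibitem{Le} J. Lehec, \emph{A direct proof of the functional Santal\'o inequality}, C. R. Math. Acad. Sci. Paris \textbf{347} (2009), 55--58.

\bibitem{MP} J. M. Marco and J. Parcet, \emph{On the natural representation of $S(\Omega)$ into $L^2(\mathcal{P}(\Omega))$: discrete harmonics and Fourier transform}, J. Combin. Theory Ser. A \textbf{100} (2002), 153--175.

\bibitem{Ma} K. Marton, \emph{A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory \textbf{32} (1986), 445--446.

\bibitem{Od} A. M. Odlyzko, \emph{On subspaces spanned by random selections of $\pm 1$ vectors}, J. Combin. Theory Ser. A \textbf{47} (1988), 124--133.

\bibitem{Pr} R. Prosanov, \emph{Chromatic numbers of spheres}, Discrete Math. \textbf{341} (2018), 3123--3133.

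\bibitem{Ra1} A. M. Raigorodskii, \emph{On a bound in Borsuk's problem}, Russian Math. Surveys \textbf{54} (1999), 453--454.

\bibitem{Ra2} A. M. Raigorodskii, \emph{On the chromatic number of a space}, Russian Math. Surveys \textbf{55} (2000), 351--352.

\bibitem{Ra3} A. M. Raigorodskii, \emph{On the chromatic numbers of spheres in $\R^n$}, Combinatorica \textbf{32} (2012), 111--123.

\bibitem{RY} A. Rao and A. Yehudayoff, \emph{Anticoncentration and the exact gap-Hamming problem}, SIAM J. Discrete Math. \textbf{36} (2022), 1071--1092.

\bibitem{Ro} C. A. Rogers, \emph{Covering a sphere with spheres}, Mathematika \textbf{10} (1963), 157--164.

\bibitem{Wi} H. S. Witsenhausen, \emph{Spherical sets without orthogonal point pairs}, Amer. Math. Monthly \textbf{81} (1974), 1101--1102.

\end{thebibliography}

\end{document}
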